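\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\essinf}{\operatorname{ess\,inf}}
\allowdisplaybreaks

\title[One point source]{One point source determines almost every sound speed in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the determination of the sound speed and the potential in a wave
equation in $\R^3$ from the wave of one point source placed outside the
unknown region. We prove global uniqueness for almost every medium, in the
sense of both measure and category: no other bounded measurable medium in the
same region produces the same data. There is no smallness assumption and no
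condition on the rays. The same holds for one incident plane wave and for the
heat equation. The proof rests on an almost sure subexponential bound for the
meromorphically continued resolvent.
\\
{\bf Key words.} inverse coefficient problem, single measurement, point source,
fixed angle scattering, resonances
\\
{\bf AMS subject classifications.} 35R30, 35P25, 35B34
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this article is the recovery of spatially varying coefficients
of hyperbolic and parabolic equations from one experiment on a medium which is
initially at rest.

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary such that
$\R^3\setminus\ov\Omega$ is connected. By a {\it medium} we mean a pair $(m,q)$
of real-valued functions in $L^\infty(\R^3)$ such that
$$
\essinf m>0,\qquad m=1\ \mbox{ and }\ q=0\quad\mbox{outside }\Omega .
$$
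Here $m^{-1/2}$ is the sound speed and $q$ is the potential. We fix
$p\notin\ov\Omega$ and consider, for $k=2$ or $k=1$,
\begin{equation}\tag{1.1}
m(x)\partial_t^ku-\Delta u+q(x)u=\delta(x-p)\delta(t)
\quad\mbox{in }\R^3\times\R,\qquad u|_{t<0}=0 .
\end{equation}

We ask the following question.

{\it Given a non-empty open set $\omega\subset\R^3\setminus\ov\Omega$, does
$u|_{\omega\times(0,\infty)}$ determine the medium?}

The standard tool for a single measurement is the method of Bukhgeim and
Klibanov \cite{BK}. The difference of two solutions satisfies an equation with
a right-hand side $g(x,t)f(x)$, and a Carleman estimate controls $f$ provided
that
\begin{equation}\tag{1.2}
|g(x,t_0)|\ge r_0>0,\qquad x\in\ov\Omega,
\end{equation}
at a time $t_0$ when the state is known. See Imanuvilov and Yamamoto \cite{IY}
and Huang, Imanuvilov and Yamamoto \cite{HIY}, which is our starting point.
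Condition (1.2) says that the whole unknown region is already excited at time
$t_0$. For hyperbolic equations one also needs a convex weight. In (1.1) the
initial state vanishes in $\Omega$, and uniqueness is a long-standing problem;
see Klibanov, Li and Niu \cite{KLN}. The closest results known to us are as
follows.

{\bf Sound speeds.}\\
Romanov \cite{Ro} and Ma, Potenciano-Machado and Salo \cite{MPS} treat speeds
close to a constant. Oksanen, Rakesh and Salo \cite{ORS} distinguish the
Euclidean metric from other metrics by finitely many plane waves. In
\cite{KLN} one point source is used, the geodesics are assumed regular, and
time derivatives are replaced by finite differences.

{\bf Potentials ($m=1$).}\\
Romanov and Yamamoto \cite{RY} use one impulsive input under a smallness
condition. Rakesh and Salo prove uniqueness from two opposite plane waves
\cite{RS1}, and from one plane wave for almost symmetric or horizontally
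controlled perturbations \cite{RS2}. For one plane wave, Stefanov \cite{St}
proves local uniqueness near generic potentials and uniqueness for generic
{\it pairs}. These statements do not exclude that a generic potential shares
its data with a distant one. The preprint \cite{Si} states a one-wave theorem
for smooth potentials; we have not verified it and do not use it.

{\bf Special inputs and compact manifolds.}\\
Helin, Lassas and Oksanen \cite{HLO} encode infinitely many sources in one
input. Alberti, Sanna and Santacesaria \cite{ASS} use a random input for
finite-dimensional classes of coefficients. Feizmohammadi and Krupchyk
\cite{FK} study one passive measurement on closed manifolds, where a complete
system of eigenfunctions is available.
\\

We keep the physical source in (1.1) and answer the question affirmatively for
almost every medium. To explain this term, let
$$
X=\{W\in C^\infty(\R^3;\R);\ \operatorname{supp}W\subset\ov\Omega\}
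$$
with its Fr\'echet topology. We fix an {\it arbitrary} medium $(m_0,q_0)$ and
one of the two families
\begin{align*}
&\mbox{(S)}\qquad (m,q)=(m_0+W,\,q_0),\quad\mbox{where we assume }q_0\ge0,\\
&\mbox{(P)}\qquad (m,q)=(m_0,\,q_0+W).
\end{align*}
Let $X_0$ be the open set of those $W\in X$ for which $(m,q)$ is a medium. For
$(m_0,q_0)=(1,0)$, the families consist of all smooth sound speeds and all
smooth potentials, respectively, which are trivial outside $\Omega$.

Fix $\chi\in C_0^\infty((0,1)^3)$ with $0\le\chi\le1$ and $\chi\not\equiv0$. For
$j\ge1$ let $\QQ_j$ be the set of the cubes $Q=2^{-j}(n+[0,1]^3)$,
$n\in\mathbb{Z}^3$, contained in $\Omega$, and let $\QQ=\bigcup_j\QQ_j$. For
$0<\ep\le\essinf m_0$ and a bounded sequence $z=(z_Q)_{Q\in\QQ}$ we set
\begin{equation}\tag{1.3}
\chi_Q(x)=e^{-j^2}\chi(2^jx-n),\qquad W_z=\ep\sum_{Q\in\QQ}z_Q\chi_Q .
\end{equation}
We take the $z_Q$ independent and uniformly distributed in $[-1,1]$. Then
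$W_z\in X_0$ and $\|W_z\|_{C^N}\le C_N\ep$ for every $N$.

We call $\GG\subset X_0$ {\it full} if it is a dense $G_\delta$ subset of $X_0$
and, for each such $\ep$, we have $W_z\in\GG$ with probability one.
\\

{\bf Theorem 1 (global uniqueness by one point source).}\\
{\it For each of the families {\rm(S)}, {\rm(P)} and each $p\notin\ov\Omega$,
there is a full set $\GG$ with the following property. Let $(m,q)$ correspond
to $W\in\GG$, let $(\wt m,\wt q)$ be any medium, and let $u,\wt u$ be the
solutions to {\rm(1.1)}. Let $\omega\subset\R^3\setminus\ov\Omega$ be a
non-empty open set. Assume that either

{\rm(i)} $k=2$ and $u=\wt u$ in $\omega\times(0,\infty)$, or

{\rm(ii)} $k=1$ and $u=\wt u$ in $\omega\times(t_1,t_2)$ for some
$0\le t_1<t_2$.

\noindent Then $\wt m=m$ and $\wt q=q$.}
\\

Next we fix $\theta_0\in S^2$. For $\kappa>0$, the equation
$(-\Delta+q-\kappa^2m)v=0$ has a unique solution such that
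$v-e^{i\kappa x\cdot\theta_0}$ is outgoing (e.g., \cite{CK}, Chapter 8). The
scattering amplitude $\alpha$ is defined by
$$
v(r\theta)=e^{i\kappa r\theta\cdot\theta_0}
+\alpha(\kappa,\theta)\frac{e^{i\kappa r}}{r}+o(r^{-1}),\qquad r\to\infty .
$$

{\bf Theorem 2 (global uniqueness in fixed angle scattering).}\\
{\it For each of the families {\rm(S)}, {\rm(P)} and each $\theta_0\in S^2$,
there is a full set $\GG$ with the following property. If $(m,q)$ corresponds
to $W\in\GG$, and $(\wt m,\wt q)$ is any medium such that $\wt\alpha=\alpha$ on
a non-empty open subset of $(0,\infty)\times S^2$, then $\wt m=m$ and
$\wt q=q$.}
\\

Only the first medium is required to be typical. The second one may be rough
and far from the first, and may differ from it in both coefficients. Caustics
and trapped rays are allowed. We do not prove uniqueness for {\it every}
medium, and we obtain no stability estimate.

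The key is that, in almost every medium, the snapshots of one wave span a dense
subspace of $H^2(\Omega)$. Their inner products are determined by the data,
through a stationary form of Blagoveshchenskii's identity (see \cite{Be}).
Therefore one experiment determines the outcome of all experiments. The density
fails in a homogeneous medium. We derive it from a bound for the resolvent in
the whole complex plane. By reciprocity, the second variation of the logarithm
of the Fredholm determinant is given by the {\it square} of the Green function,
and logarithmic derivatives of entire functions are small on average.

Section 2 states two key lemmata, which are proved in Sections 3 and 4. In
Section 5 we prove Theorems 1 and 2. Section 6 contains further consequences,
including one for an inverse source problem.

\section{Two key lemmata}

The operator $A=m^{-1}(-\Delta+q)$ with domain $H^2(\R^3)$ is self-adjoint and
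bounded below in $L^2(\R^3,m\,dx)$, and its graph norm is equivalent to the
$H^2$-norm. The Dirac mass $\delta_p$ belongs to the dual of this domain. For
$t>0$, the solution to (1.1) is $A^{-1/2}\sin(tA^{1/2})\delta_p$ if $k=2$, and
$e^{-tA}\delta_p$ if $k=1$.

For $\zeta\in\C$ we set
$$
\Phi_\zeta(x)=\frac{e^{-\zeta|x|}}{4\pi|x|},\qquad
R_0(\zeta)F(x)=\int_\Omega\Phi_\zeta(x-y)F(y)\,dy,
$$
$$
V_\zeta=q+\zeta^2(m-1),\qquad K(\zeta)=V_\zeta R_0(\zeta).
$$
Then $R_0(\zeta):L^2(\Omega)\to H^2(\Omega)$ is an entire family of bounded
operators, and $K(\zeta)$ is an entire family of Hilbert--Schmidt operators on
$L^2(\Omega)$.

We call $\zeta$ a {\it resonance} if $\sigma+K(\zeta)\sigma=0$ for some non-zero
$\sigma\in L^2(\Omega)$. The resonant state $\phi=R_0(\zeta)\sigma$, which is
defined on all of $\R^3$, then satisfies
\begin{equation}\tag{2.1}
\sigma=-V_\zeta\phi,\qquad(-\Delta+q+\zeta^2m)\phi=0\quad\mbox{in }\R^3 .
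\end{equation}
If $\zeta\ge0$, then $\phi=O(|x|^{-1})$ and $\nabla\phi=O(|x|^{-2})$. Multiplying
by $\ov\phi$ and integrating, we see that
\begin{equation}\tag{2.2}
\mbox{no $\zeta\ge0$ satisfying $q+\zeta^2m\ge0$ a.e. is a resonance.}
\end{equation}
By the analytic Fredholm theorem the resonances are discrete. Away from them
$I+R_0V_\zeta$ is invertible on $L^2(\Omega)$ and on $H^2(\Omega)$, and its
inverse is meromorphic in $\C$. We set
\begin{equation}\tag{2.3}
R(\zeta)=R_0(I+V_\zeta R_0)^{-1}=(I+R_0V_\zeta)^{-1}R_0:
L^2(\Omega)\longrightarrow H^2(\Omega),
\end{equation}
and $\|R(\zeta)\|$ always denotes the norm between these two spaces. For large
real $\zeta$, extending $F$ by zero, we have
\begin{equation}\tag{2.4}
R(\zeta)F=\big((A+\zeta^2)^{-1}(F/m)\big)\big|_\Omega .
\end{equation}

The incident wave is
$$
\psi_0(\zeta)=\Phi_\zeta(\cdot-p)\quad\mbox{for Theorem 1},\qquad
\psi_0(\zeta)=e^{-\zeta x\cdot\theta_0}\quad\mbox{for Theorem 2}.
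$$
In both cases $\psi_0$ is entire with values in $H^2(\Omega)\setminus\{0\}$. The
total wave $\psi(\zeta)=(I+R_0V_\zeta)^{-1}\psi_0(\zeta)$ is meromorphic with
values in $H^2(\Omega)$, is real-valued for real $\zeta$, and satisfies
\begin{equation}\tag{2.5}
(-\Delta+q+\zeta^2m)\psi(\zeta)=0\quad\mbox{in }\Omega .
\end{equation}

In the two lemmata, the medium is the member of (S) or (P) with $W=W_z$. Thus
$V_\zeta$ is affine in $z$, and
\begin{equation}\tag{2.6}
\frac{\partial V_\zeta}{\partial z_Q}=a(\zeta)\chi_Q,\qquad
a(\zeta)=\ep\zeta^2\ \mbox{ for (S)},\qquad a(\zeta)=\ep\ \mbox{ for (P)}.
\end{equation}
Let $\Gamma_\rho=\{\zeta\in\C;\ \rho/4\le|\zeta|\le\rho\}$, and let $d\lambda$ be
the area measure on $\C$.
\\

{\bf Lemma 1 (growth of the continued resolvent).}\\
{\it For almost every $z$ there is a constant $C>0$ such that
$$
\int_{\Gamma_{2^n}}\|R(\zeta)\|^{1/2}\,d\lambda(\zeta)\le e^{Cn^2}
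$$
for all sufficiently large integers $n$.}
\\

{\bf Lemma 2 (every resonance is excited).}\\
{\it For almost every $z$, there are no $\zeta\in\C$ and non-zero
$\sigma\in L^2(\Omega)$ such that
$$
\sigma+K(\zeta)\sigma=0,\qquad\int_\Omega\sigma\,\psi_0(\zeta)\,dx=0 .
$$}

Lemma 1 is the main new estimate. It is false for the homogeneous medium, since
$R_0(\zeta)$ grows exponentially for $\operatorname{Re}\zeta<0$. Fractional
moments of Green functions of random operators go back to Aizenman and
Molchanov \cite{AM}. Holomorphic dependence of determinants on the potential,
and random perturbations of complex symmetric operators, were used to count
resonances by Christiansen and Hislop \cite{CH} and by Sj\"ostrand \cite{Sj}.

For the point source, Lemma 2 says that no resonant state vanishes at $p$. This
is a condition of the type introduced by Fattorini \cite{Fa} in control theory.
We verify it by transversality, in the manner of Uhlenbeck \cite{Uh}; see also
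Klopp and Zworski \cite{KZ}.

\section{Proof of Lemma 1}

In this section $\rho$ is sufficiently large. The constants $C>0$ may depend on
$\Omega,m_0,q_0,\chi,\ep$, but not on $\rho$, $\zeta$, $z$ or the cubes.

{\bf First Step.}\\
For $|\zeta|\le3\rho$ we claim that
\begin{equation}\tag{3.1}
\Phi_\zeta=P_\zeta+\Psi_\zeta,
\end{equation}
where $P_\zeta$ is a polynomial in $x$ and, on the ball
$B=\{|x|<\operatorname{diam}\Omega\}$,
\begin{equation}\tag{3.2}
\deg P_\zeta+|P_\zeta(0)|\le C\rho,\qquad|\Psi_\zeta(x)|\le\frac C{|x|},\qquad
\|\Psi_\zeta-\Phi_0\|_{H^2(B)}\le C\rho^3 .
\end{equation}

If $\operatorname{Re}\zeta\ge0$, we take $P_\zeta=0$. Indeed
$$
\Phi_\zeta(x)-\Phi_0(x)=-\frac\zeta{4\pi}\int_0^1e^{-s\zeta|x|}\,ds
$$
is Lipschitz continuous, and its derivatives of order at most two are bounded by
$C\rho^3/|x|$ in $B$. If $\operatorname{Re}\zeta<0$, we write
$$
\Phi_\zeta(x)=\Phi_{-\zeta}(x)
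-\frac1{2\pi}\sum_{i=0}^\infty\frac{\zeta^{2i+1}|x|^{2i}}{(2i+1)!},
$$
and let $P_\zeta$ consist of the terms of the series with $i\le C_0\rho$. For a
large fixed $C_0$, the inequality $N!\ge(N/e)^N$ shows that the rest of the
series is bounded in $C^2(\ov B)$ uniformly in $\rho$. This proves the claim.

Let $S_\zeta$ be the integral operator on $\Omega$ with kernel
$\Psi_\zeta(x-y)$. The Newtonian potential maps $L^2(\Omega)$ into
$H^2(\Omega)$, and so (3.2) gives
\begin{equation}\tag{3.3}
\|S_\zeta\|_{\rm HS}\le C,\qquad
\|S_\zeta\|_{L^2(\Omega)\to H^2(\Omega)}\le C\rho^3,
\end{equation}
where HS refers to the Hilbert--Schmidt norm on $L^2(\Omega)$.

{\bf Second Step.}\\
We recall the regularized determinant $\det_2(I+K)$ (Simon \cite{Sim},
Chapter 9). It is an entire function of the Hilbert--Schmidt operator $K$, and
equals $\det(I+K)e^{-\tr K}$ if $K$ has finite rank. It vanishes exactly when
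$I+K$ is not invertible. Elsewhere its logarithmic derivative in the direction
$K'$ is $\tr[((I+K)^{-1}-I)K']$.

We set $D(z,\zeta)=\det_2(I+K(\zeta))$, which makes sense for all bounded
complex sequences $z$. We claim that
\begin{equation}\tag{3.4}
\log|D(z,\zeta)|\le M:=C_1\rho^5\qquad
\mbox{if }|\zeta|\le3\rho\mbox{ and }\sup_Q|z_Q|\le10 .
\end{equation}

By (3.1) we have $K=K_1+K_2$, where $K_1$ has the kernel
$V_\zeta(x)P_\zeta(x-y)$ and $K_2=V_\zeta S_\zeta$. The rank $r$ of $K_1$ is at
most $C\rho^3$, and
$$
|\tr K_1|=\Big|P_\zeta(0)\int_\Omega V_\zeta\,dx\Big|\le C\rho^3,\qquad
\|K_2\|_{\rm HS}\le C\rho^2,\qquad\|K\|\le e^{C\rho}.
$$
Choose an orthonormal basis $(e_i)$ of $L^2(\Omega)$ with $K_1e_i=0$ for $i>r$.
Hadamard's inequality for the finite sections of $I+K$ gives
$$
|D|\le\liminf_{N\to\infty}\prod_{i=1}^N
\|e_i+Ke_i\|\,e^{-\operatorname{Re}(Ke_i,e_i)} .
$$
For $i>r$ the $i$-th factor is at most $\exp(\frac12\|K_2e_i\|^2)$, by
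$1+s\le e^s$. Since $\sum_{i\le r}(K_1e_i,e_i)=\tr K_1$, the product of the first
$r$ factors is at most $(1+\|K\|)^r\exp(|\tr K_1|+r\|K_2\|)$. This proves (3.4).

For $z\in[-2,2]^\QQ$ we have $|W_z|\le2\ep\sum_{j\ge1}e^{-j^2}\le\frac45\ep$. By
(2.2) there is $\zeta_*>0$ which is not a resonance for any such $z$. The map
$z\mapsto W_z\in L^\infty$ is continuous on the compact product space
$[-2,2]^\QQ$, and so $|D(z,\zeta_*)|\ge1/C$ there. The function
$M-\log|D(z,\cdot)|$ is superharmonic, and it is non-negative in the disc
$|\zeta-\zeta_*|\le2\rho$, which contains $\Gamma_\rho$. The mean value inequality
yields
\begin{equation}\tag{3.5}
\int_{\Gamma_\rho}\big(M-\log|D(z,\zeta)|\big)\,d\lambda(\zeta)\le C\rho^7,
\qquad z\in[-2,2]^\QQ .
\end{equation}

{\bf Third Step.}\\
If $\zeta$ is not a resonance, then $R(\zeta)$ has the kernel $G(x,y)$ given by
\begin{equation}\tag{3.6}
G(\cdot,y)=(I+R_0V_\zeta)^{-1}\Phi_\zeta(\cdot-y)\in L^2(\Omega),
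\qquad y\in\ov\Omega .
\end{equation}
The two expressions in (2.3) are transposes of each other, so that
$G(x,y)=G(y,x)$. Differentiating $\log D$ twice and using (2.6), we obtain
\begin{equation}\tag{3.7}
\frac{\partial^2\log D}{\partial z_Q\partial z_{Q'}}
=-a(\zeta)^2\tr(\chi_QR\chi_{Q'}R)=-a(\zeta)^2J_{QQ'},
\end{equation}
where
$$
J_{QQ'}=\int_\Omega\int_\Omega\chi_Q(x)\chi_{Q'}(y)\,G(x,y)^2\,dxdy .
$$
With $\E$ denoting the expectation in $z$, we will prove
\begin{equation}\tag{3.8}
\E\int_{\Gamma_\rho}|J_{QQ'}|^{1/4}\,d\lambda\le C\rho^7
\qquad\mbox{for all }Q,Q'\in\QQ .
\end{equation}

Let $d$ be an entire function with $d(0)\ne0$ and $|d(t)|\le e^L|d(0)|$ for
$|t|\le8$, where $L\ge2$. By Jensen's formula it has at most $CL$ zeros $t_i$ in
$|t|\le4$. By Landau's lemma (\cite{Ti}, Section 3.9, Lemma $\alpha$),
$$
\Big|\frac{d'(t)}{d(t)}-\sum_i\frac1{t-t_i}\Big|\le CL,\qquad|t|\le2 .
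$$
Cauchy's estimate gives $|(\log d)''(t)|\le CL+\sum_i|t-t_i|^{-2}$ for $|t|\le1$.
Since $s\mapsto s^{1/4}$ is subadditive,
\begin{equation}\tag{3.9}
\int_{-1}^1|(\log d)''(t)|^{1/4}\,dt
\le CL+\sum_i\int_{-1}^1|t-t_i|^{-1/2}\,dt\le CL .
\end{equation}

Let $Q\ne Q'$. We freeze $\zeta\in\Gamma_\rho$ and the coordinates of $z$ other
than $\xi=(z_Q,z_{Q'})$. For $b\in\{(1,0),(0,1),(1,1)\}$ we set
$f_b=|(b\cdot\nabla_\xi)^2\log D|^{1/4}$. For $\xi\in[-2,2]^2$, inequalities (3.4)
and (3.9) give
$$
\int_{-1}^1f_b(\xi+tb)\,dt\le C\big(2+M-\log|D(\xi,\zeta)|\big),
$$
which is trivially true if $D(\xi,\zeta)=0$. We integrate over $[-2,2]^2$, whose
translate by $tb$ contains $[-1,1]^2$. Then we integrate over $\Gamma_\rho$ and
use (3.5). The result is
$$
\int_{\Gamma_\rho}\int_{[-1,1]^2}f_b\,d\xi\,d\lambda\le C\rho^7 .
$$
The mixed derivative in (3.7) is a linear combination of these three second
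derivatives, and $|a(\zeta)|\ge\ep$ on $\Gamma_\rho$. Averaging over the frozen
coordinates, we reach (3.8). For $Q=Q'$ the same argument applies with the one
variable $z_Q$.

{\bf Fourth Step.}\\
We now estimate $R(\zeta)$ by finitely many $J_{QQ'}$. Let $z\in[-1,1]^\QQ$, and
let $\zeta\in\Gamma_\rho$ not be a resonance. By (3.6), the symmetric function
$$
H(x,y):=G(x,y)-\Phi_0(x-y)
=(\Phi_\zeta-\Phi_0)(x-y)-R_0(\zeta)\big(V_\zeta G(\cdot,y)\big)(x)
$$
is continuous on $\ov\Omega\times\ov\Omega$. We set $\Lambda=1+\max|H|$. Then
$\|V_\zeta G(\cdot,y)\|_{L^2(\Omega)}\le C\rho^2\Lambda$, and (3.1) gives
$$
H(\cdot,y)=(\Psi_\zeta-\Phi_0)(\cdot-y)-S_\zeta\big(V_\zeta G(\cdot,y)\big)+\Pi_y,
$$
where $\Pi_y$ is a polynomial of degree at most $C\rho$. By (3.2) and (3.3), the
first two terms on the right have $H^2(\Omega)$-norm at most $C\rho^5\Lambda$.
Since $H^2(\Omega)\subset C^{1/2}(\ov\Omega)$, it follows that
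$\max_{\ov\Omega}|\Pi_y|\le C\rho^5\Lambda$.

For every polynomial $\Pi$ of degree at most $N$ we have Markov's inequality
$\max_{\ov\Omega}|\nabla\Pi|\le CN^2\max_{\ov\Omega}|\Pi|$. It follows from the
one-dimensional inequality and the interior cone property of $\Omega$. Applying
it twice, we obtain $\|H(\cdot,y)\|_{H^2(\Omega)}\le C\rho^9\Lambda$ for all
$y\in\ov\Omega$. Hence
\begin{equation}\tag{3.10}
\|R(\zeta)\|\le C\rho^9\Lambda
\end{equation}
and, by the symmetry of $H$,
\begin{equation}\tag{3.11}
|H(x,y)-H(x',y')|\le C\rho^9\Lambda\big(|x-x'|^{1/2}+|y-y'|^{1/2}\big).
\end{equation}

Choose $j$ with $\rho^{20}\le2^j<2\rho^{20}$. Let $|H|$ attain its maximum at
$(x_0,y_0)$, and put $H_0=H(x_0,y_0)$. By the cone property there are
$Q,Q'\in\QQ_j$ within distance $C2^{-j}$ of $x_0$ and $y_0$ respectively. By
(3.11), $|H-H_0|\le C\Lambda/\rho$ on $Q\times Q'$. Consider the probability
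measure
$$
d\nu=c_j^{-2}\chi_Q(x)\chi_{Q'}(y)\,dxdy,\qquad
c_j=e^{-j^2}2^{-3j}\int\chi\,dx .
$$
Since $\int\Phi_0(x-y)^2\,d\nu\le C4^j$, we have
$$
\eta:=\|G-H_0\|_{L^2(\nu)}\le C(\Lambda/\rho+2^j).
$$
Moreover
$$
c_j^{-2}|J_{QQ'}|=\Big|\int G^2\,d\nu\Big|
\ge|H_0|^2-2|H_0|\eta-\eta^2\ge\frac12(\Lambda-1)^2-3\eta^2 .
$$
For large $\rho$ we absorb the term $C\Lambda^2/\rho^2$, and obtain
$\Lambda^2\le C(4^j+c_j^{-2}|J_{QQ'}|)$. By (3.10) and $j\le C\log\rho$,
$$
\|R(\zeta)\|^{1/2}\le e^{C(\log\rho)^2}
\Big(1+\sum_{Q,Q'\in\QQ_j}|J_{QQ'}|^{1/4}\Big).
$$
The sum has at most $C\rho^{120}$ terms. Therefore (3.8) yields
$$
\E\int_{\Gamma_{2^n}}\|R(\zeta)\|^{1/2}\,d\lambda\le e^{C_2n^2}
$$
for large $n$. The probability that this integral exceeds $e^{(C_2+1)n^2}$ is at
most $e^{-n^2}$. Lemma 1 follows from the Borel--Cantelli lemma.
$\blacksquare$

\section{Proof of Lemma 2}

{\bf First Step.}\\
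We define $T(z,\zeta):L^2(\Omega)\to L^2(\Omega)\times\C$ by
$$
T(z,\zeta)\sigma=\Big(\sigma+K(\zeta)\sigma,\
\int_\Omega\sigma\,\psi_0(\zeta)\,dx\Big).
$$
It is a Fredholm operator of index $-1$. Let $\mathcal B$ be the set of the
triples $(z,\zeta,\sigma)$ with $z\in[-1,1]^\QQ$, $\|\sigma\|=1$ and
$T(z,\zeta)\sigma=0$. The relation $\sigma=-K\sigma$, where $K$ is compact and
norm continuous in $(z,\zeta)$, shows that $\mathcal B\cap\{|\zeta|\le N\}$ is a
compact metrizable space for every $N$. We have to prove that the projection of
$\mathcal B$ to $z$ is a null set.

For a finite set $\mathcal F\subset\QQ$, we call a triple
{\it $\mathcal F$-regular} if the derivative of $T(z,\zeta)\sigma$ with respect
to $((z_Q)_{Q\in\mathcal F},\sigma)$, as a complex linear map, is surjective.
This is an open condition. We claim that each triple in $\mathcal B$ is
$\mathcal F$-regular for some $\mathcal F$.

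Put $\phi=R_0(\zeta)\sigma$. The derivative with respect to $z_Q$ is
$(a(\zeta)\chi_Q\phi,0)$. Here $a(\zeta)\ne0$, because in case (S) zero is not a
resonance by (2.2). The range of $T$ is closed and of finite codimension. Hence
it suffices to show that if $(w,c)\in L^2(\Omega)\times\C$ annihilates this range
and all $(\chi_Q\phi,0)$ in the bilinear pairing, then $(w,c)=0$. These
conditions read
$$
w+R_0V_\zeta w+c\,\psi_0(\zeta)=0,\qquad
\int_\Omega\chi_Q\,w\phi\,dx=0\quad\mbox{for all }Q\in\QQ .
$$
The first one shows that $w\in H^2(\Omega)$, so that $w\phi$ is continuous.
Letting $Q$ shrink to a point, we obtain $w\phi=0$ in $\Omega$. By (2.1), $\phi$
is a non-zero solution to a Schr\"odinger equation with bounded potential. By
unique continuation, $\{\phi\ne0\}$ is dense in $\Omega$. Thus $w=0$, and then
$c=0$ because $\psi_0(\zeta)\ne0$. The claim is proved.

{\bf Second Step.}\\
There are countably many sets $\mathcal F$, and so we may fix one, with $d$
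elements. The projection to $z$ of the $\mathcal F$-regular part of $\mathcal B$
is a countable union of compact sets, hence measurable. By Fubini's theorem we
may freeze the $z_Q$ with $Q\notin\mathcal F$.

Let $\xi=(z_Q)_{Q\in\mathcal F}$ range over $\C^d$, and let $\Sigma$ be the set of
all $\mathcal F$-regular triples $(\xi,\zeta,\sigma)$ with $\sigma\ne0$ and
$T\sigma=0$. The map $(\xi,\zeta,\sigma)\mapsto T\sigma$ is holomorphic, and its
derivative has index $d$. By the implicit function theorem, $\Sigma$ is a second
countable complex manifold of dimension $d$. It is invariant under multiplication
of $\sigma$ by non-zero scalars. Hence the projection $\pi:\Sigma\to\C^d$ has
rank at most $d-1$ everywhere.

The image of a holomorphic map of rank at most $d-1$ is covered by countably many
complex submanifolds of $\C^d$ of dimension less than $d$. Indeed, on each
component of its domain, the constant rank theorem applies where the rank is
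maximal. The remaining points form a proper analytic subset, which is a countable
union of complex manifolds of smaller dimension, and we conclude by induction on
the dimension of the domain.

Each of these submanifolds lies locally in the zero set of a non-zero holomorphic
function, and so meets $\R^d$ in a set of Lebesgue measure zero. Thus
$\pi(\Sigma)\cap\R^d$ is a null set, and Lemma 2 follows. $\blacksquare$

\section{Proofs of Theorems 1 and 2}

We call a medium {\it complete} if the functions $\psi(\zeta)$, with $\zeta$ not
a resonance, span a dense subspace of $H^2(\Omega)$. By the Hahn--Banach theorem
and meromorphy, the real values $\zeta>\zeta_0$ then suffice, for any large
$\zeta_0$. Let $\GG$ be the set of those $W\in X_0$ for which the medium is
complete. The first three steps show that $\GG$ is full, and the last two give
the uniqueness.

{\bf First Step.}\\
Let $z$ be as in Lemma 1, and let $\ell$ be a continuous linear functional on
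$H^2(\Omega)$. We prove:
\begin{equation}\tag{5.1}
\mbox{if $\ell\circ R(\zeta)$ has no poles, then $\ell=0$.}
\end{equation}

For $F\in L^2(\Omega)$, the function $h(\zeta)=\ell(R(\zeta)F)$ is entire, and so
$|h|^{1/2}$ is subharmonic. By Lemma 1 and the mean value inequality on unit
discs, $|h(\zeta)|\le e^{Cn^2}$ for $|\zeta|=2^{n-1}$ and large $n$. Hence $h$ has
order zero. By (2.4) and the spectral theorem, $h(\zeta)\to0$ as
$\zeta\to+\infty$. An entire function of order less than $1/2$ which is bounded
on a ray is constant, by the Phragm\'en--Lindel\"of theorem. Therefore $h=0$.

For large real $\zeta$ we define $w_\zeta\in L^2(\R^3)$ by
\begin{equation}\tag{5.2}
\int_{\R^3}m\,w_\zeta f\,dx=\ell\big(((A+\zeta^2)^{-1}f)|_\Omega\big),
\qquad f\in L^2(\R^3).
\end{equation}
We have just shown that $w_\zeta=0$ in $\Omega$. The resolvent identity gives
$$
w_\zeta-w_{\zeta'}=(\zeta'^2-\zeta^2)(A+\zeta'^2)^{-1}w_\zeta .
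$$
Thus $(A+\zeta'^2)^{-1}w_\zeta=0$ in $\Omega$ for $\zeta'\ne\zeta$, and by
continuity also for $\zeta'=\zeta$. Since $A$ has real coefficients, the choice
$f=\ov{w_\zeta}$ in (5.2) gives $\int m|w_\zeta|^2dx=0$. Every element of
$H^2(\Omega)$ is of the form $((A+\zeta^2)^{-1}f)|_\Omega$, and so $\ell=0$. This
proves (5.1).

{\bf Second Step.}\\
Let $z$ be as in both lemmata. We show that the medium is complete. Suppose that
$\ell(\psi(\zeta))=0$ identically. The functionals
$\ell_\zeta=\ell\circ(I+R_0V_\zeta)^{-1}$ on $H^2(\Omega)$ are meromorphic in
$\zeta$ and satisfy
$$
\ell_\zeta\circ(I+R_0V_\zeta)=\ell,\qquad\ell_\zeta(\psi_0(\zeta))=0 .
$$
Assume that $\ell_\zeta$ has a pole at $\zeta_1$, with leading Laurent
coefficient $\ell_*\ne0$. Then
$$
\ell_*=-\ell_*\circ R_0(\zeta_1)V_{\zeta_1},\qquad\ell_*(\psi_0(\zeta_1))=0 .
$$
The first identity shows that $\ell_*$ is continuous for the $L^2$-norm, that is,
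$\ell_*(v)=\int_\Omega\sigma v\,dx$ with $0\ne\sigma\in L^2(\Omega)$. Since the
kernel of $R_0$ is symmetric, the two identities become
$$
\sigma+K(\zeta_1)\sigma=0,\qquad\int_\Omega\sigma\,\psi_0(\zeta_1)\,dx=0 .
$$
This contradicts Lemma 2. Hence $\ell\circ R(\zeta)=\ell_\zeta\circ R_0(\zeta)$
has no poles, and $\ell=0$ by (5.1). Therefore $W_z\in\GG$ almost surely.

{\bf Third Step.}\\
Let $(v_i)$ be a dense sequence in $H^2(\Omega)$. Let $O_{in}$ be the set of those
$W\in X_0$ for which some finite linear combination of the $\psi(\zeta)$ is at
distance less than $1/n$ from $v_i$. A point $\zeta$ which is not a resonance
remains so under small changes of $W$, and $\psi(\zeta)$ depends continuously on
$W$. Hence $O_{in}$ is open, and $\GG=\bigcap_{i,n}O_{in}$ is a $G_\delta$ set.

Given $W\in X_0$, we apply the Second Step with the corresponding medium in place
of $(m_0,q_0)$. We find $W+W_z\in\GG$ with $\ep$ arbitrarily small. Thus $\GG$ is
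dense, and so it is full.

{\bf Fourth Step.}\\
Let $(m,q)$ be complete, and let $(\wt m,\wt q)$ be a medium with the same data.
We show that for all large real $\zeta$,
\begin{equation}\tag{5.3}
\psi(\zeta)=\wt\psi(\zeta),\qquad
\partial_\nu\psi(\zeta)=\partial_\nu\wt\psi(\zeta)\qquad
\mbox{on }\partial\Omega,
\end{equation}
where $\partial_\nu$ is the outward normal derivative. We extend $\psi$ to $\R^3$
by $\psi=\psi_0-R_0(V_\zeta\psi)$, and likewise $\wt\psi$. Then
$\psi-\wt\psi\in H^2_{\rm loc}(\R^3)$ solves $(-\Delta+\zeta^2)v=0$ in the
connected set $\R^3\setminus\ov\Omega$. Hence (5.3) holds as soon as
$\psi=\wt\psi$ in a non-empty open subset of that set.

For the point source and large real $\zeta$ we have
$\psi(\zeta)=(A+\zeta^2)^{-1}\delta_p$. This is the Laplace transform of $u$ at
$\zeta$ if $k=2$, and at $\zeta^2$ if $k=1$. In case (ii) of Theorem 1, the
equality $u=\wt u$ in $\omega$ extends to all $t>0$ by analyticity in $t$. In both
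cases $\psi=\wt\psi$ in $\omega$, which gives (5.3).

For the plane wave, $\psi(-i\kappa)$ is the scattering solution. Since $\alpha$ is
analytic in $\theta$, the amplitudes agree on all of $S^2$ for $\kappa$ in an
interval. By Rellich's lemma, $\psi(-i\kappa)=\wt\psi(-i\kappa)$ outside a ball.
Thus (5.3) holds for these $\zeta=-i\kappa$, and by meromorphy for large real
$\zeta$.

{\bf Fifth Step.}\\
For large real $\zeta,\zeta'$, Green's formula and (2.5) give
$$
(\zeta^2-\zeta'^2)\int_\Omega m\,\psi(\zeta)\psi(\zeta')\,dx
=\int_{\partial\Omega}\big(\psi(\zeta')\partial_\nu\psi(\zeta)
-\psi(\zeta)\partial_\nu\psi(\zeta')\big)\,dS .
$$
By (5.3), and by continuity when $\zeta=\zeta'$, we obtain
\begin{equation}\tag{5.4}
\int_\Omega m\,\psi(\zeta)\psi(\zeta')\,dx
=\int_\Omega\wt m\,\wt\psi(\zeta)\wt\psi(\zeta')\,dx .
\end{equation}

Fix $\mu>0$ so large that $q+\mu m\ge0$ and $\wt q+\mu\wt m\ge0$, and set
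$$
L=-\Delta+q+\mu m,\qquad\wt L=-\Delta+\wt q+\mu\wt m .
$$
To a finite sum $v=\sum c_i\psi(\zeta_i)$ with large real $\zeta_i$, we associate
$\wt v=\sum c_i\wt\psi(\zeta_i)$. These two functions have the same Cauchy data on
$\partial\Omega$. Moreover $Lv=m\sum c_i(\mu-\zeta_i^2)\psi(\zeta_i)$, and
similarly for $\wt L\wt v$. Therefore (5.4) implies
\begin{equation}\tag{5.5}
\int_\Omega m^{-1}|Lv|^2\,dx=\int_\Omega\wt m^{-1}|\wt L\wt v|^2\,dx .
\end{equation}

Let $f\in H^{3/2}(\partial\Omega)$, and let $U,\wt U\in H^2(\Omega)$ solve $LU=0$
and $\wt L\wt U=0$ with boundary value $f$. By completeness there are finite sums
$v_n\to U$ in $H^2(\Omega)$. By (5.5), $\wt L\wt v_n\to0$ in $L^2(\Omega)$. Also
$\wt v_n|_{\partial\Omega}=v_n|_{\partial\Omega}\to f$ in
$H^{3/2}(\partial\Omega)$. The elliptic estimate for the Dirichlet problem yields
$\wt v_n\to\wt U$ in $H^2(\Omega)$. Consequently
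$$
\partial_\nu\wt U=\lim_{n\to\infty}\partial_\nu\wt v_n
=\lim_{n\to\infty}\partial_\nu v_n=\partial_\nu U .
$$
Thus $L$ and $\wt L$ have the same Dirichlet-to-Neumann map.

We now use the theorem of Sylvester and Uhlmann \cite{SU}, in the form for bounded
potentials \cite{NSU}: in a smooth bounded domain of $\R^3$, a potential
$V\in L^\infty$ for which zero is not a Dirichlet eigenvalue of $-\Delta+V$ is
determined by its Dirichlet-to-Neumann map. It gives
$q+\mu m=\wt q+\mu\wt m$. Taking two values of $\mu$, we obtain $m=\wt m$ and
$q=\wt q$. Theorems 1 and 2 are proved. $\blacksquare$

\section{Concluding Remarks}

{\bf 6-1.}
By duality, completeness also gives uniqueness for an inverse source problem with
a sensor at one single point.
\\
{\bf Proposition 1 (inverse source problem with one sensor).}\\
{\it Let $(m,q)$ correspond to an element of the set $\GG$ constructed for
Theorem 1. Let $k\in\{1,2\}$, let $g\in C_0^\infty(0,\infty)$ be not identically
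zero, and let $f\in L^2(\Omega)$ be extended by zero. If
$$
m\partial_t^ku-\Delta u+qu=g(t)f(x)\quad\mbox{in }\R^3\times\R,\qquad u|_{t<0}=0,
$$
and $u(p,t)=0$ for all $t>0$, then $f=0$.}

{\bf Proof.}\\
The solution is continuous and exponentially bounded in $t$ with values in
$H^2(\R^3)$. For large real $s$, the Laplace transform of $u(p,\cdot)$ is
$$
\widehat g(s)\,\big((A+s^k)^{-1}(f/m)\big)(p)
=\widehat g(s)\int_\Omega f\,\psi(s^{k/2})\,dx .
$$
The zeros of $\widehat g$ are isolated. Hence $\int_\Omega f\psi(\zeta)\,dx=0$ for
all large $\zeta$, and $f=0$ by completeness. $\blacksquare$

In a homogeneous medium the same sensor sees only the spherical means of $f$
about $p$. So an exceptional set of media cannot be avoided in Proposition 1.
\\

{\bf 6-2.}
Lemma 1 has a consequence in scattering theory which does not involve any source.
\\
{\bf Proposition 2 (completeness of resonant states).}\\
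{\it For almost every $z$, the generalized resonant states, that is, the ranges
of the coefficients of the principal parts of $R(\zeta)$ at its poles, span a
dense subspace of $H^2(\Omega)$.}

{\bf Proof.}\\
If $\ell$ annihilates all these ranges, then $\ell\circ R(\zeta)$ has no poles.
Hence $\ell=0$ by (5.1). $\blacksquare$
\\

{\bf 6-3.}
Completeness is sufficient for uniqueness, and we do not claim that it is
necessary. It fails, for example, when $\Omega$ and the medium are symmetric about
a plane through $p$. Our argument does not decide whether such media are
determined by one source. For $k=2$ it also uses the whole half-line $t>0$, and it
gives no result for a finite observation time.

\end{document}
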